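\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.09in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\M}{\mathcal M}
\newcommand{\U}{\mathcal U}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\Hn}{\mathcal H^{n-1}}
\newcommand{\ep}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Large nodal sets for quasianalytic metrics]{Failure of Yau's nodal upper bound for quasianalytic metrics in every conformal class of dimension at least three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

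\begin{abstract}
On any closed real analytic manifold of dimension at least three, every analytic conformal class contains metrics that violate Yau's upper bound on nodal volume and lie in any prescribed non-analytic Denjoy--Carleman class. For weights of moderate growth, the loss is at least a power of the loss in Hezari's upper bound.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected manifold of dimension $n$ with a metric $g$. We write $Z_{\psi_\lambda}$ for the zero set of a real eigenfunction, $-\Delta_g\psi_\lambda=\lambda\psi_\lambda$. Yau \cite{Y} conjectured that $\Hn(Z_{\psi_\lambda})$ is comparable to $\sqrt\lambda$, and Donnelly and Fefferman \cite{DF} proved this for real analytic metrics. For smooth metrics, Logunov \cite{Lo1,Lo2} proved a polynomial upper bound and the conjectured lower bound. Recent preprints of OpenAI show that the conjectured upper bound holds on smooth surfaces \cite{O1}, fails for some smooth metrics on $S^3$ and $S^2\times\T^2$ \cite{O2}, and fails by a power of $\lambda$ for a smooth metric on $S^4\times S^1$ \cite{O3}.

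The Denjoy--Carleman classes $C^\M$ fill the range between these two regularities. Put $\mu_j=\M_j^{1/j}$; the class is the analytic one exactly when $\mu_j$ is bounded. For weights of moderate growth, Hezari \cite{He} proved
\begin{equation}\label{upper}
\Hn(Z_{\psi_\lambda})\le C\sqrt\lambda\,\big(\mu_{\lfloor\sqrt\lambda\rfloor}\big)^{\theta}
\end{equation}
with $\theta=1$, and Li \cite{Li} lowered the exponent to some $\theta=\theta(n)<1$. The extra factor may grow very slowly. Moreover, the smaller classes are quasianalytic, so they contain none of the compactly supported perturbations from which the smooth counterexamples are built. One could therefore hope that Yau's bound survives in some class beyond the analytic one. We show that it does not, whatever the manifold and the conformal structure.

\begin{theo}\label{main}
Let $(M,g_0)$ be a closed connected real analytic Riemannian manifold of dimension $n\ge3$, and let $\M$ be a weight sequence with $\mu_j\to\infty$. There is $h\in C^\M(M)$ such that $g=e^{2h}g_0$ has eigenfunctions $\psi_{\lambda_i}$, $\lambda_i\to\infty$, with
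$$\Hn(Z_{\psi_{\lambda_i}})/\sqrt{\lambda_i}\longrightarrow\infty .$$
\end{theo}

Together with \cite{DF} and \cite{O1}, this decides the question in every dimension.

\begin{coro}
Let $M$ be a closed connected analytic manifold of dimension $n\geq2$. Yau's upper bound holds for all $C^\M$ metrics on $M$ if and only if $n=2$ or $C^\M=C^\omega$.
\end{coro}

Under the hypotheses of \cite{He,Li}, the form of the loss in \eqref{upper} is also correct.

\begin{theo}\label{rate}
If in addition $\M$ has moderate growth, then $h$ can be chosen so that
$$\Hn(Z_{\psi_{\lambda_i}})\ge\sqrt{\lambda_i}\,\big(\mu_{\lfloor\sqrt{\lambda_i}\rfloor}\big)^{\beta},$$
where $\beta>0$ depends only on $n$ and $\M$.
\end{theo}

For instance, in the quasianalytic class $\M_j=(\log(j+e))^j$ of \cite[Theorem 1.2]{He}, the three-sphere carries a conformally round metric with nodal areas at least $c\sqrt{\lambda_i}(\log\lambda_i)^\beta$. For Gevrey weights the loss is a power of $\lambda$. Our $\beta$ is small, and we do not determine the best exponent in \eqref{upper}.

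We follow the outline of \cite{O2,O3}: corrugate a logarithmic envelope while keeping a Hessian inequality, fill it with randomly weighted wave packets, count sign changes, correct the metric, and repeat. The two-step corrugation in Section \ref{sec:profile} is that of \cite{O2}, and its self-similar iteration is modelled on \cite{O3}. The packets are analytic quasimodes as in \cite{Sj,DSZ}.

Two further ideas are needed in the absence of cutoffs. First, the packets must be attached to a mode that is accurate up to an exponentially small error. In \cite{O2,O3} this is a spherical harmonic on a region where the metric stays round, but a quasianalytic perturbation leaves no region unchanged. We use a Gaussian beam along an elliptic closed geodesic instead. The classical beam \cite{Ra} has error only $O(\lambda^{-\infty})$, and its construction involves small divisors. We show that all the nearly resonant terms can be absorbed into a small analytic change of the metric, defined on the whole manifold (Lemma \ref{central}). Second, the final correction must also be analytic. We obtain it by duality and propagation of smallness (Lemma \ref{correction}).

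\section{Conformal metrics in the ultradifferentiable setting}

\subsection{Denjoy--Carleman classes}
A \emph{weight sequence} is a nondecreasing log-convex sequence $\M=(\M_j)_{j\geq0}$ with $\M_0=1$. Then $\mu_j$ is nondecreasing. A function belongs to $C^\M$ if locally $|\partial^\alpha f|\le C^{|\alpha|+1}|\alpha|!\,\M_{|\alpha|}$. This class is stable under products and composition. The sequence has \emph{moderate growth} if $\M_{i+j}\le C^{i+j}\M_i\M_j$. In that case \cite[Lemma 7.1]{He} gives $b>0$ with
\begin{equation}\label{moderate}
\mu_i\le C(i/j)^b\mu_j,\qquad i\ge j\ge1.
\end{equation}

Cover $M$ by finitely many compact pieces of analytic charts, and let $\|f\|_\M$ be the supremum of $|\partial^\alpha f|/(|\alpha|!\M_{|\alpha|})$ over these pieces and all $\alpha$. Let $M_t$ be the union of the complex polydiscs of radius $t$ centered in the pieces. By Cauchy's estimates,
\begin{equation}\label{cauchy}
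\|f\|_\M\le\sup_{M_t}|f|\cdot\sup_{j\geq 0}\,t^{-j}/\M_j .
\end{equation}
The last factor is finite for every $t>0$ when $\mu_j\to\infty$. We call a family of functions \emph{analytically bounded} if it is bounded on some fixed $M_t$.

\subsection{The eigenvalue equation}
Differential operators, distances and integrals refer to $g_0$. Put $\varkappa=(n-2)/2$. A function $\psi$ is an eigenfunction of $e^{2h}g_0$ with eigenvalue $\lambda$ if and only if $u=e^{\varkappa h}\psi$ solves
$$P_hu:=\Delta u+\lambda e^{2h}u-V_hu=0,\qquad V_h=\varkappa\Delta h+\varkappa^2|\nabla h|^2 .$$
The derivative of $P_h$ in the direction $q$ is multiplication by
$L(q)=2\lambda e^{2h}q-\varkappa e^{-2\varkappa h}\operatorname{div}(e^{2\varkappa h}\nabla q)$. Its transpose is
$$\A f=2\lambda e^{2h}f-\varkappa\operatorname{div}\big(e^{2\varkappa h}\nabla(e^{-2\varkappa h}f)\big),\qquad \int L(q)f=\int q\,\A f .$$
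Pairing $\A f$ with $e^{-2\varkappa h}f$ gives, for $\lambda\ge1$,
\begin{equation}\label{coercive}
\|f\|_{L^2}\le C\|\A f\|_{L^2}.
\end{equation}

\subsection{An elliptic closed geodesic}\label{sec:class}
By \cite{Gr} we may regard $M$ as an analytic submanifold of $\R^\ell$, and hence of a large torus $\T^\ell$. By a trigonometric polynomial on $M$ we mean the restriction of a real one on $\T^\ell$. Choose affine functions $y_1,\dots,y_n$ that map an open subset of $M$ diffeomorphically onto $\{|y|<2\}$. Let $\gamma$ be the circle $y_1^2+y_2^2=1$, $y_3=\dots=y_n=0$ in this chart. The functions
$$x_1=y_1^2+y_2^2-1,\qquad x_j=y_{j+1}\ \ (2\le j\le n-1),\qquad \sigma=x_1^4$$
are analytic on all of $M$. With $\theta=\arg(y_1+iy_2)$, the pair $(x,\theta)$ is a coordinate system near $\gamma$.

A smooth function whose $2$-jet along $\gamma$ is analytic is a $C^2$ limit of analytic functions with the same $2$-jet. Indeed, by Cartan's theorems \cite{Ca} we can subtract an analytic function with this jet, write the remainder as a smooth combination of analytic generators of the cube of the ideal of $\gamma$, and approximate the coefficients. After an analytic conformal change of $g_0$, we may therefore assume that $\gamma$ is a geodesic with arclength $\theta$ and that $R(\cdot,\gamma')\gamma'=0$. These conditions prescribe the value, the normal gradient and the normal Hessian of the conformal factor on $\gamma$.

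Let $d=\operatorname{dist}(\cdot,\gamma)$ and fix a small $d_0>0$. Choose a smooth function $D$ with $D=d^2$ for $d\le d_0$ and $D\ge d_0^2$ elsewhere. Put $h_*=-\omega^2D/2$ and
$$\U=\{h\text{ real analytic}:\ h-h_*=O(d^3),\ \|h-h_*\|_{C^2}<\ep_*\}\ne\emptyset .$$
We fix a large $\omega$ in the set of full measure described in Section \ref{sec:phase}, and then a small $\ep_*$. The size requirements arise in Sections \ref{sec:central} and \ref{sec:profile} and do not depend on $h\in\U$. For every $h\in\U$, the curve $\gamma$ is a geodesic of $e^{2h}g_0$ with normal Jacobi equation $Y''+\omega^2Y=0$.

\section{Proof of the main theorems}

Both theorems follow from the next statement.

\begin{prop}\label{key}
There is $\beta_0=\beta_0(n)>0$ such that for each $h\in\U$ there are $c,C,k_0>0$ with the following property. For every $T\ge2$ and every integer $k\ge\max(k_0,T^2)$, there is $h'=h+p+q\in\U$ with
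$$\sup_{M_c}|p|\le C/k,\qquad \sup_{M_{c/T^2}}|q|\le e^{-ck/T},$$
such that, for all smooth $h''$ in some $C^2$ neighborhood of $h'$, the metric $e^{2h''}g_0$ has an eigenfunction with
$$|\lambda-k^2|\le Ck,\qquad \Hn(Z_{\psi_\lambda})\ge c\,k\,T^{\beta_0}.$$
\end{prop}

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
Start with any $h_1\in\U$. Given $h_i\in\U$, apply the proposition with $T$ so large that $cT^{\beta_0}>2i$. With $T$ fixed, \eqref{cauchy} shows that $\|p+q\|_\M\to0$ as $k\to\infty$. So we obtain $h_{i+1}\in\U$, as close to $h_i$ in $\|\cdot\|_\M$ as we like, and a $C^2$ neighborhood of $h_{i+1}$ in which every metric has an eigenfunction with $\lambda>i$ and nodal measure at least $i\sqrt\lambda$. Choose the increments so small that $h_i$ converges in $\|\cdot\|_\M$ and the limit lies in all these neighborhoods.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{rate}}]
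We use the same iteration with $T=\mu_k^{1/(3+2b)}$. By \eqref{moderate}, $T^2\le k$ for large $k$. We must check that $\|q\|_\M\to0$. Let $J=\lceil c'k/T\rceil$ with $c'$ small. By \eqref{moderate}, $\mu_J\ge c''T^{-b}\mu_k\ge T^2/c$ for large $k$. Hence
$$\sup_j\frac{(T^2/c)^j}{\M_j}\le\max_{1\le j\le J}\Big(\frac{\mu_J}{\mu_j}\Big)^j\le\max_{1\le j\le J}\big(C(J/j)^b\big)^j\le e^{C'J},$$
where $C'$ depends only on $\M$. For small $c'$, \eqref{cauchy} gives $\|q\|_\M\le e^{-ck/(2T)}\to0$. The nodal measure is at least $ck\mu_k^{\beta_0/(3+2b)}$, so any $\beta<\beta_0/(3+2b)$ works.
\end{proof}

\section{Proof of Proposition \ref{key}}

\subsection{Profiles, the central mode, and wave packets}
Let $W=e^{2h}$. We say that a function $\phi$ is \emph{$A$-admissible} at a point $z$, with radius $r\le1/\omega$, if it has a $C^3$ minorant $\underline\phi\le\phi$ on $B(z,r)$ with $\underline\phi(z)=\phi(z)$ and the following properties. With $\xi=\nabla\underline\phi(z)$ and $m=|\xi|$, we have
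$$m\ge1/A,\qquad |\nabla^j\underline\phi|\le Am\,r^{1-j}\quad\text{on }B(z,r),\quad j=2,3,$$
and there is $\eta\perp\xi$ with $|\eta|^2=m^2+W(z)$ such that, at $z$,
\begin{equation}\label{bracket}
\B:=\nabla^2\underline\phi(\xi,\xi)+\nabla^2\underline\phi(\eta,\eta)+\tfrac12\nabla W\cdot\xi\ \ge\ \frac{m^3}{Ar}.
\end{equation}
This is a quantitative form of H\"ormander's bracket condition. The next two lemmas are proved in Sections \ref{sec:profile} and \ref{sec:central}.

\begin{lemm}\label{profile}
There are $\beta_1=\beta_1(n)>0$, a small coordinate ball $\mathbb B\subset\{d>d_0/3\}$, and $CT$-Lipschitz functions $\phi_T$ on $M$, $T\ge2$, with these properties.
\begin{itemize}
\item[(a)] On $\{d\le d_0/4\}$, $\phi_T$ is independent of $T$ and equals $-d^2/2+O(d^3)$.
\item[(b)] For each $d_1>0$ there is $A$ such that, for all $T$ and all $h\in\U$, $\phi_T$ is $A$-admissible at each $z$ with $d(z)\ge d_1$, and $m(z)r(z)\ge1/(AT)$. If $B(z,r(z))$ meets $\mathbb B$, the minorant is $\phi_T$ itself.
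\item[(c)] $\int_{\mathbb B}|\nabla\phi_T|\ge cT^{\beta_1}$.
\end{itemize}
\end{lemm}

\begin{lemm}\label{central}
Let $h\in\U$. There are $c,C,r_0>0$ and an analytic function $\Phi$ on $\{d\le r_0\}$, defined modulo $2\pi i$, with $\Re\Phi=-\omega d^2/2+O(d^3)$, such that the following holds for all large integers $k$. There are a real $\lambda$ with $|\lambda-k^2|\le Ck$, a real analytic function $p$ on $M$ with $p=O(d^4)$ and $\sup_{M_c}|p|\le C/k$, and a function $U=e^{k\Phi+f}$ on $\{d\le r_0\}$ with $\|f\|_{C^2}\le C$, such that
$$|P_{h+p}U|\le e^{-ck}|U| .$$
\end{lemm}

\begin{lemm}\label{packet}
Let $h$ range over an analytically bounded family and let $\lambda=k^2+O(k)$. Suppose that $\phi$ is $A$-admissible at $z$ and that $N_0=kmr$ is large. Then there is a nowhere vanishing function $b$ on $B(z,2cr)$ such that, with $t=\operatorname{dist}(\cdot,z)$,
\begin{gather*}
\tfrac12e^{k\phi(z)-Ckmt}\le|b|\le2e^{k\phi-ckmt^2/r},\qquad |P_hb|\le Cr^{-2}e^{-cN_0}|b|,\\
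|\nabla\arg b|\ge km/2,\qquad|\nabla^j\log b|\le Ckm\,r^{1-j}\quad(j=1,2).
\end{gather*}
The constants are uniform, and we may take $c\le1/(2A)$.
\end{lemm}

\begin{proof}
Use normal coordinates at $z$ divided by $r$, and divide $\underline\phi-\phi(z)$ by $mr$. Then $r^2P_h=\tilde\Delta+N_0^2\tilde W+N_0\tilde V$ with $\tilde W=W/m^2$. All coefficients are holomorphic and bounded on a fixed complex ball. In these units $|\xi|=1$, $1\le|\eta|\le C$ and $1/A\le\B\le C$.

Put $R=\nabla^2\underline\phi(0)-\B\,(|\xi|^2+|\eta|^2)^{-1}\mathrm{Id}$. Then $R(\xi,\xi)+R(\eta,\eta)+\frac12\nabla\tilde W\cdot\xi=0$. This is exactly the condition for the existence of a real symmetric matrix $I$ with $I\xi=-R\eta$ and $I\eta=R\xi+\frac12\nabla\tilde W$, and $I$ can be taken bounded. The quadratic polynomial vanishing at $0$ with gradient $\xi+i\eta$ and Hessian $R+iI$ solves $\nabla S\cdot\nabla S+\tilde W=0$ up to $O(|X|^2)$. Use its restriction to the noncharacteristic hyperplane $\xi^\perp$ as Cauchy data. The Cauchy--Kovalevskaya theorem gives an exact solution $S$ on a fixed ball with the same $2$-jet. Thus $\Re S\le\underline\phi-c|X|^2$ near $0$.

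Choose holomorphic coordinates in which $2\nabla S\cdot\nabla=\partial_1$. Solve $\partial_1a+(\tilde\Delta S+\tilde V)a=0$ with $a=1$ on $\{X_1=0\}$. For $e^{N_0S}ag$, the equation becomes $\partial_1g=N_0^{-1}Qg$, where $Q$ is a holomorphic operator of order two. Put $g_0=1$ and $g_{j+1}=\int_0^{X_1}Qg_j$. On the domain where $\varrho:=c-|X_1|-|X'|>0$, Cauchy's estimates and induction give
$$|g_j|\le C^jj!\,\varrho^{-j},\qquad |Qg_j|\le C_1(j+1)^2C^jj!\,\varrho^{-j-2}.$$
So $g=\sum_{j\le c'N_0}N_0^{-j}g_j$ equals $1+O(1/N_0)$ on a smaller ball and solves the equation there up to $O(e^{-cN_0})$. Take $b=e^{k\phi(z)+N_0S}ag$ and shrink the ball.
\end{proof}

\subsection{Correcting the metric}
The next two lemmas are proved in Section \ref{sec:correction}.

\begin{lemm}\label{correction}
Let $h$ range over an analytically bounded family, let $\lambda=k^2+O(k)$ be real, and fix $c_0\in(0,1)$ and $C_0$. There are $\ep,c,k_0>0$ with the following property. Let $T\geq 2$, $k\ge\max(k_0,T^2)$ and $N=k/T$. Let $\phi$ be $C_0T$-Lipschitz, and let $u$ be a real smooth function such that
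$$|u|+|\nabla u|+|\nabla^2u|\le e^{\ep N}e^{k\phi},\qquad|P_hu|\le e^{-c_0N}e^{k\phi},$$
and such that every ball of radius $\ep/T^2$ contains a point where $|u|\ge e^{-\ep N}e^{k\phi}$. Then there are a trigonometric polynomial $q$ and a real function $w$ with
$$P_{h+\sigma q}(u+w)=0,\qquad\|e^{-k\phi}w\|_{L^2}\le e^{-c_0N/2},\qquad\sup_{M_{c/T^2}}|\sigma q|\le e^{-c_0N/4}.$$
\end{lemm}

\begin{lemm}\label{simple}
Let $h$ be analytic, $\lambda\geq1$, and $P_hu=0$ with $u\ne0$ real. There are a trigonometric polynomial $q$, arbitrarily small on a fixed $M_t$, and $u'$ arbitrarily close to $u$ in $L^2$, such that $\ker P_{h+\sigma q}=\R u'$.
\end{lemm}

\subsection{The random superposition}

\begin{proof}[\textbf{Proof of Proposition \ref{key}}]
Take $\Phi,p,\lambda,U$ from Lemma \ref{central}. For large $k$, the functions $h+p$ lie in $\U$ and form an analytically bounded family. Write $P=P_{h+p}$ and $N=k/T$. Since $N\ge\sqrt k$, powers of $k$ are $e^{o(N)}$.

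Decrease $r_0<d_0/4$ so that $\Re\Phi\le\phi_T-d^2$ for $d\le r_0$, and put $a=r_0^2/8$. Define
$$\phi=\max(\Re\Phi,\ \phi_T-a)\quad\text{on }\{d\le r_0\},\qquad\phi=\phi_T-a\quad\text{elsewhere}.$$
For $r_0/2\le d\le r_0$ we have $\Re\Phi\le\phi-a$. Let $B_0$ be $U$ times a cutoff that equals $1$ for $d\le r_0/2$ and is supported in $\{d<r_0\}$.

The compact set $\Sigma=\{\phi=\phi_T-a\}$ stays a fixed distance from $\gamma$, so $\phi$ is $A$-admissible at each of its points. Choose a $(kT)^{-1}$-dense subset $\{z_j\}_{j\geq 1}$ of $\Sigma$ with at most $k^C$ points. Let $B_j=\chi_jb_j$, where $b_j$ is the packet at $z_j$ and $\chi_j\ge0$ is a standard cutoff, equal to $1$ on $B(z_j,cr_j/2)$ and supported in $B(z_j,cr_j)$. Since $c/T\le m_jr_j$ and $m_j\le CT$, Lemmas \ref{central} and \ref{packet} give
$$|\nabla^lB_j|\le k^Ce^{k\phi}\quad(l\le2),\qquad|PB_j|\le e^{-2c_0N}e^{k\phi},\qquad\sum_{j\ge0}|B_j|^2\ge c\,e^{2k\phi},$$
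for some $c_0\in(0,1)$ depending only on $h$. The last bound comes from the nearest $z_j$ on $\Sigma$, and from $B_0$ off $\Sigma$.

Let $u=\Re\sum_jX_jB_j$ with independent standard complex Gaussians $X_j$. With probability tending to $1$ as $k\to\infty$, all $|X_j|\le k$, and $|u|\ge e^{-\ep N}e^{k\phi}$ at every point of a fixed $\ep/(2T^2)$-dense set of at most $k^C$ points. Then $u$ satisfies the hypotheses of Lemma \ref{correction}.

We now count sign changes. On $\mathbb B$ we have $c\le|\nabla\phi_T|\le CT$. By Lemma \ref{profile}(c) and dyadic pigeonholing, there is $m_*$ such that
$$E=\{z\in\mathbb B:\ m_*\le|\nabla\phi_T|\le2m_*\}\quad\text{satisfies}\quad m_*|E|\ge cT^{\beta_1}/\log T.$$
If $z\in E$ and $B_j(z)\ne0$, then $m_j$ is comparable to $m_*$, by the Hessian bound in the definition of admissibility. Put $t=c_1/(km_*)$ with $c_1$ small, so that $t\le Cr_j/N$. Work in the coordinates of $\mathbb B$, and let $\vartheta_{jl}$ be the increment of $\arg b_j$ from $z$ to $z+te_l$. Lemma \ref{packet} gives $|\vartheta_{jl}|\le\pi/2$ and $\sum_{l=1}^n\sin^2\vartheta_{jl}\ge c$.

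Let $\mathbf b(z)$ be the vector $(B_j(z))_j$ normalized to length one. The correlation $\operatorname{cor}_l$ of $u(z)$ and $u(z+te_l)$ satisfies
$$2(1-\operatorname{cor}_l)=|\mathbf b(z)-\mathbf b(z+te_l)|^2\ge\sum_j|\mathbf b_j(z)|^2\sin^2\vartheta_{jl}.$$
So there is one direction $e=e_l$ for which $\operatorname{cor}_l\le1-c$ on a subset of $E$ of measure at least $|E|/n$. At each point $z$ of this subset, the event
\begin{equation}\label{signs}
u(z)\ge c\,e^{k\phi(z)},\qquad u(z+te)\le-c\,e^{k\phi(z+te)}
\end{equation}
has probability bounded below. By Fubini's theorem, with probability bounded below, \eqref{signs} holds on a subset of $E$ of measure at least $c|E|$. Fix a realization with this property that also satisfies the hypotheses of Lemma \ref{correction}.

For a continuous function $v$, put
$$\mathcal S(v)=t^{-1}\,\big|\{z\in\mathbb B:\ v(z)v(z+te)<0\}\big|.$$
On a line parallel to $e$, each zero of $v$ accounts for length at most $t$ of this set. The projection inequality \cite[2.10.25]{Fe} therefore gives $\Hn(\{v=0\})\ge c\,\mathcal S(v)$. By Fatou's lemma, $\mathcal S$ is lower semicontinuous under $L^2$ convergence.

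Apply Lemma \ref{correction}. By Chebyshev's inequality, $|w|<ce^{k\phi}$ outside a set of measure $Ce^{-c_0N}$, which is negligible compared with $|E|\geq k^{-C}$. Hence
$$\mathcal S(u+w)\ge ckm_*|E|\ge ckT^{\beta_1/2}.$$
By Lemma \ref{simple} and semicontinuity, we may make $\lambda$ simple while keeping this bound with a smaller $c$. Let $h'$ be the resulting conformal factor. It lies in $\U$ because $p$ and $\sigma$ are $O(d^4)$. A simple eigenvalue and its normalized eigenfunction depend continuously on the conformal factor in $C^2$. So the bound persists near $h'$, and the proposition holds with $\beta_0=\beta_1/2$.
\end{proof}

\section{Proof of the existence of the central mode}\label{sec:central}

In this section we prove Lemma \ref{central}. Fix $h\in\U$ and write $W=e^{2h}$.

\subsection{The phase}\label{sec:phase}
Let $O$ be the holonomy of the normal bundle of $\gamma$, an orthogonal map determined by $g_0$. The linearized return map of the geodesic flow preserves the two spaces of complex Jacobi fields with $Y'=\pm i\omega Y$, and acts on them as $e^{\pm2\pi i\omega}O$. Let $\kappa=(\kappa_1,\dots,\kappa_{n-1})$ be the eigenvalues of $e^{2\pi i\omega}O$, and let $\kappa'$ be any eigenvalue of the linearized return map. By the Borel--Cantelli lemma, almost every $\omega$ satisfies
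\begin{equation}\label{dioph}
|\kappa^\alpha-\kappa'|\ge c|\alpha|^{-n-1}\quad(|\alpha|\ge2),\qquad\kappa^\alpha\ne1\quad(|\alpha|\geq1),
\end{equation}
for $\alpha\in\mathbb N^{n-1}$. This is the set of full measure used in Section \ref{sec:class}.

We use P\"oschel's theorem \cite{Po} in the following form. Suppose a holomorphic germ fixing $0$ has an invertible diagonalizable linear part, and a subfamily $\kappa$ of its eigenvalues satisfies the first condition in \eqref{dioph} for all eigenvalues $\kappa'$. Then the germ has a complex invariant manifold tangent to the corresponding eigenspace, on which it is holomorphically conjugate to its linear part.

Apply this to the complexified return map. In linearizing coordinates on the invariant manifold, each Taylor monomial of the restricted symplectic form is multiplied by some $\kappa^\alpha\ne1$. The form is invariant, so it vanishes. The flow-out of this manifold is thus a complex Lagrangian in the unit cosphere bundle. Along $\gamma$ it is spanned by the flow direction and the fields with $Y'=i\omega Y$, so it is the graph of a closed holomorphic $1$-form $dS$ near $\gamma$. We normalize $S=\theta$ on $\gamma$ and put $\Phi=iS$. Then
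$$\nabla\Phi\cdot\nabla\Phi+W=0,\qquad\Re\Phi=-\omega d^2/2+O(d^3).$$
The field $\nabla S$ has linearization $Y'=i\omega Y$. Hence, in the coordinates $(x,\theta)$,
\begin{equation}\label{field}
\nabla\Phi=i\partial_\theta-\omega\,x\cdot\partial_x+(Q(\theta)x)\cdot\partial_x+O(|x|)\,\partial_\theta+O(|x|^2)\,\partial_x .
\end{equation}
The analytic matrix $Q$ comes from the normal connection and the choice of coordinates. It does not depend on $\omega$ or $h$.

\subsection{Coordinates whose monomials extend to the whole manifold}
The function
$$\Theta=\frac{2(y_1-iy_2)}{1+y_1^2+y_2^2}$$
is analytic on $M$ and satisfies $|\Theta|\le1$. Near $\gamma$ it equals $e^{-i\theta}\zeta(x_1)$, where $\zeta=1+O(x_1^2)$ is real. So $\bar\Theta=\zeta^2/\Theta$, and $(x,\Theta)$ are holomorphic coordinates near $\gamma$ with $\Theta\partial_\Theta=i\partial_\theta$.

Choose $\tau>0$ so small that $g_0$, $h$ and $\Phi$ are holomorphic for $|\Im\theta|\le4\tau$ and small $x$. Let $r>0$ be small. By Mergelyan's theorem, applied to the union of a disc and an interval, for any $\ep_1>0$ there is a real polynomial $s(t)=t+O(t^2)$ with
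$$|s(t)-t|\le\ep_1\quad\text{for complex }|t|\le re^{\tau/2},\qquad|s(x_j)|\le re^{\tau}\quad\text{on all of }M.$$
Use $s_j=s(x_j)$ and $\Theta$ as coordinates near $\gamma$. Let $\mathfrak A$ be the Banach algebra of series
$$G=\sum_{\alpha\in\mathbb N^{n-1},\,m\in\mathbb Z}G_{\alpha m}s^\alpha\Theta^m,\qquad\|G\|=\sum|G_{\alpha m}|\,r^{|\alpha|}e^{\tau\max(2m,-m)}<\infty .$$
We call $|\alpha|$ the degree of a monomial. Put $\mathcal D=\Theta\partial_\Theta-\omega\,s\cdot\partial_s$ and write
$$\nabla\Phi=\mathcal D+a_0\,\Theta\partial_\Theta+\sum_{j\geq1}a_j\partial_{s_j},$$
where all the coefficients $a_0,a_j$ vanish at $s=0$. We can arrange
\begin{equation}\label{small}
\|a_0\|\le\tfrac1{100},\qquad\|a_j\|\le\tfrac{\omega r}{100},\qquad\|W-1\|\le\tfrac1{100},\qquad\|\zeta^2\|\le e^\tau .
\end{equation}
Indeed, with $x$ in place of $s$, these hold with room to spare by \eqref{field}, provided $\omega$ is large in terms of $Q$ and $r$ is small. As $\ep_1\to0$, the norms in the $s$ coordinates converge to those in the $x$ coordinates. We now fix $r$ and $s$.

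The monomial $s^\alpha\Theta^m$ is an eigenvector of $\mathcal D$ with eigenvalue $m-\omega|\alpha|$. Define the resonant set
$$\mathcal R=\{(\alpha,m):\ |\alpha|\ge4,\ \ \omega|\alpha|/2\le m\le2\omega|\alpha|\}.$$
For $|\alpha|\ge4$ and $(\alpha,m)\notin\mathcal R$ we have
\begin{equation}\label{elliptic}
|m-\omega|\alpha||\ge\tfrac13(|m|+\omega|\alpha|).
\end{equation}
Let $\delta\in\mathfrak A$ be supported in $\mathcal R$. Two facts about it drive the construction.

First, \emph{$\delta$ extends to all of $M$}. On a fixed neighborhood $M_c$ we have $|s_j|\le re^{3\tau/2}$, and the holomorphic extensions of $\Theta$ and $\bar\Theta$ are bounded by $e^{\tau/2}$. Since $m\ge|\alpha|$ on $\mathcal R$, each monomial is bounded on $M_c$ by its norm. Thus $\delta+\bar\delta$ is a real analytic function on $M$, it is $O(d^4)$, and
\begin{equation}\label{global}
\sup_{M_c}|\delta+\bar\delta|\le2\|\delta\|.
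\end{equation}

Second, \emph{its conjugate is nonresonant}. Near $\gamma$ we have $\bar\delta=\sum\overline{\delta_{\alpha m}}\,s^\alpha\zeta^{2m}\Theta^{-m}$. This series has degree at least $4$ and contains only negative powers of $\Theta$. By \eqref{small}, $\|\bar\delta\|\le\|\delta\|$.

\subsection{The linear equation}
Let $\mathfrak X$ be the space of triples $X=(f,\delta,E)$. Here $E\in\mathbb C$, $\delta\in\mathfrak A$ is supported in $\mathcal R$, and $f$ has $f_{00}=0$ and is normed with the extra weight $|\alpha|+|m|$. We claim that the bounded real-linear map
$$\mathcal LX=2\nabla\Phi\cdot\nabla f+W\big(E+2\delta+2\bar\delta\big),\qquad\mathcal L:\mathfrak X\to\mathfrak A,$$
has a bounded right inverse.

Suppose first that $G$ has degree at least $4$, and let $G_{\mathcal R}$ be its resonant part. Put $E=0$, $2\delta=G_{\mathcal R}$ and $2f=\mathcal D^{-1}(G-G_{\mathcal R}-\overline{G_{\mathcal R}})$. By \eqref{elliptic}, $X$ is bounded in terms of $G$. Also $2\mathcal Df+2\delta+2\bar\delta=G$ and $\|2\mathcal Df\|\le\|G\|$. By \eqref{small} and \eqref{elliptic}, $\mathcal LX-G$ has norm at most $\|G\|/10$, and it again has degree at least $4$. A Neumann series inverts $\mathcal L$ on this subspace.

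It remains to remove the degrees $j=0,1,2,3$ of a general $G$, which we do in turn. The field $\nabla\Phi$ does not lower the degree. In degree $0$ it acts as $\Theta\partial_\Theta$, and $E$ supplies the constant term. In degree $j\ge1$ it acts as $\Theta\partial_\Theta-\omega j+(Qs)\cdot\partial_s$, a first order system of ordinary differential operators on the circle. This is Fredholm of index zero between our weighted spaces. An element of its kernel would give a homogeneous polynomial of degree $j$ invariant under $e^{2\pi i\omega}O$, and \eqref{dioph} excludes this. The claim follows.

\subsection{The nonlinear equation}
Put $U=e^{k\Phi+f}$, $\lambda=k^2+kE$ and $p=(\delta+\bar\delta)/k$. The eikonal equation gives
$$\frac{P_{h+p}U}{kU}=\mathcal LX+\Delta\Phi+R_k(X),$$
where
$$R_k(X)=\frac1k\Big(\Delta f+\nabla f\cdot\nabla f-V_{h+p}+W\big(\lambda e^{2p}-\lambda-2k^2p\big)\Big).$$
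Let $\Pi$ be the truncation of $f$ and $\delta$ to $|\alpha|+|m|\le\ep k$. After truncation, each derivative of $\delta$ or $\bar\delta$, and each further derivative of $\nabla f$, costs a factor $C\ep k$. So on a fixed ball of $\mathfrak X$, the map $X\mapsto R_k(\Pi X)$ has Lipschitz constant at most $C\ep+C/k$. Its value at $0$ is $O(1/k)$. For small fixed $\ep$ and large $k$, the contraction principle gives $X$, bounded uniformly in $k$, with
$$\mathcal LX+\Delta\Phi+R_k(\Pi X)=0 .$$

Define $U$, $\lambda$ and $p$ using $\Pi X$. Then $P_{h+p}U=-kU\,\mathcal L(X-\Pi X)$. On a sufficiently thin real tube about $\gamma$ we have $|s_j|\le r/2$ and $e^{-\tau/2}\le|\Theta|\le1$. There each monomial is at most $e^{-c(|\alpha|+|m|)}$ times its norm. Hence $\|f\|_{C^2}\le C$ and $|P_{h+p}U|\le e^{-ck}|U|$ on this tube. The bound on $p$ is \eqref{global}.

Finally, $\lambda$ may be complex. Let $\chi$ be a cutoff to the tube. Then $P_{h+p}(\chi U)=O(e^{-ck})$ and $\|\chi U\|_{L^2}\ge k^{-C}$. Taking the imaginary part of $\langle P_{h+p}\chi U,\chi U\rangle$ gives $\Im\lambda=O(e^{-ck})$, with a smaller $c$. We may therefore replace $\lambda$ by its real part. This proves Lemma \ref{central}. \qed

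\section{Proof of the correction lemmas}\label{sec:correction}

\begin{proof}[\textbf{Proof of Lemma \ref{correction}}]
Write $P=P_h$, $\rho=\ep/T^2$ and $\delta=e^{-c_0N/4}$. The notation $a\lesssim b$ means $a\le e^{C\ep N}b$ for large $k$, with $C$ independent of $\ep$. Powers of $k$ and of $1/\rho$ are $\lesssim1$. So is the ratio of two values of $e^{k\phi}$ on a ball of radius $C\rho$.

Let $\mathcal T$ be the space of trigonometric polynomials with frequencies at most $B=C_1N/\rho$, normed in $L^2(\T^\ell)$. The constant $C_1$ is chosen in Step 2. We claim that, for small $\ep$ and all real $v\in H^2(M)$,
\begin{equation}\label{dual}
\delta\,\|e^{k\phi}v\|_{L^2}\le\|e^{k\phi}Pv\|_{L^2}+\sup_{q\in\mathcal T,\ \|q\|\le1}\Big|\int q\,\sigma\A(uv)\Big| .
\end{equation}
Suppose instead that $\|e^{k\phi}v\|_{L^2}=1$ and that the right side is less than $\delta$.

\emph{Step 1: local analyticity.} Fix $z\in M$ and a large constant $R$. The function $\tilde v=e^{\sqrt\lambda t}v$ satisfies
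$$(\Delta+e^{2h}\partial_t^2-V_h)\tilde v=e^{\sqrt\lambda t}Pv .$$
This operator is elliptic, with analytic coefficients independent of $\lambda$. On a ball of radius $C\rho$ about $(z,0)$, subtract from $\tilde v$ the solution of the same equation with zero boundary values. The difference solves the homogeneous equation. By analytic regularity \cite{MN} and scaling, it extends holomorphically to a complex ball of comparable radius, with bounds in terms of its $L^2$ norm. Multiply both pieces by $e^{-\sqrt\lambda t}$ and average over $|t|<\rho$. We obtain real functions with $v=v^a+v^e$ on $B(z,R\rho)$, where $v^a$ is holomorphic on the complex ball of radius $R\rho$ and
$$|v^a|\lesssim e^{-k\phi(z)},\qquad\|v^e\|_{H^2}\lesssim\delta e^{-k\phi(z)} .$$
Likewise $u=u^a+u^e$ with $|u^a|\lesssim e^{k\phi(z)}$ and $\|u^e\|_{H^2}\lesssim\delta e^{k\phi(z)}$. The pointwise lower bound on $u$ and the bound on $\nabla u$ give $\|u\|_{L^2(B(z,2\rho))}\gtrsim e^{k\phi(z)}$. So $\sup_{B(z,2\rho)}|u^a|\gtrsim e^{k\phi(z)}$ if $\ep$ is small.

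\emph{Step 2: the function $F=\sigma\A(uv)$ is small.} Write $uv-u^av^a=uv^e+u^ev^a$. This shows that, near $z$, $F$ differs by $\lesssim\delta$ in $L^2$ from the holomorphic function $F_z=\sigma\A(u^av^a)$, and $|F_z|\lesssim1$.

Take a partition of unity $\{\chi_i\}$ on $\T^\ell$ at scale $\rho$ with $|\partial^\alpha\chi_i|\le(CN/\rho)^{|\alpha|}$ for $|\alpha|\le N$; see \cite[Section 1.4]{Ho}. Keep those $\chi_i$ whose support contains a point $z_i\in M$. Let $\pi$ be the analytic nearest point projection onto $M$, and put $G=\sum\chi_i\,F_{z_i}\circ\pi$. Then
$$\|F-G\|_{L^2(M)}\lesssim\delta,\qquad|\partial^\alpha G|\lesssim(CN/\rho)^{|\alpha|}\quad(|\alpha|\le N).$$
For large $C_1$, the Fourier truncation $q\in\mathcal T$ of $G$ therefore satisfies $|G-q|\lesssim e^{-N}$ and $\|q\|\lesssim1$. Hence $\|F\|_{L^2}^2=\int Fq+\int F(F-q)\lesssim\delta$.

\emph{Step 3: division.} We use the following inequality \cite[Theorem 4]{AEWZ}. If $f$ is holomorphic on the complex ball of radius $8\rho$ about $z$, with $|f|\le H$ there, and $E\subset B(z,2\rho)$ has at least a quarter of the measure of that ball, then
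$$\sup_{B(z,2\rho)}|f|\le CH^{1-\vartheta}\sup_E|f|^\vartheta .$$
Here $C$ and $\vartheta\in(0,1)$ depend only on $n$.

Suppose that $f_1,f_2\lesssim1$ are holomorphic on this ball, that $\sup_{B(z,2\rho)}|f_1|\gtrsim1$, and that $\|f_1f_2\|_{L^2(B(z,2\rho))}\lesssim\delta'$. The inequality shows that $|f_1|\gtrsim1$ on three quarters of $B(z,2\rho)$. By Chebyshev's inequality, $|f_2|\lesssim\delta'$ on half of it. Therefore $|f_2|\lesssim(\delta')^\vartheta$ on all of it.

Apply this first with $f_1=\sigma$ and $f_2=\A(u^av^a)$. This is allowed because $\sigma$ has bounded vanishing order, so that $\sup_{B(z,2\rho)}\sigma\geq c\rho^C$. Summing over a cover gives $\|\A(uv)\|_{L^2}\lesssim\delta^{\vartheta/2}$, and \eqref{coercive} gives $\|uv\|_{L^2}\lesssim\delta^{\vartheta/2}$. Next apply it with $f_1=e^{-k\phi(z)}u^a$ and $f_2=e^{k\phi(z)}v^a$. Summing again, we get
$$1=\|e^{k\phi}v\|_{L^2}\le e^{C\ep N}\delta^{\vartheta^2/2}.$$
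This is false for small $\ep$, which proves \eqref{dual}.

\emph{Step 4: solving the equation.} By \eqref{dual} and the Riesz representation theorem, the map $(w,q)\mapsto Pw+L(\sigma q)u$ has a linear right inverse $f\mapsto(w,q)\in L^2\times\mathcal T$ with
$$\|e^{-k\phi}w\|_{L^2}+\|q\|\le C\delta^{-1}\|e^{-k\phi}f\|_{L^2}.$$
The operator $Y(q)=P_{h+\sigma q}-P$ is multiplication by a function, and $\|q\|_{C^2}\lesssim\|q\|$ on $\mathcal T$. The equation to be solved is
$$Pw+L(\sigma q)u=-Pu-\big(Y(q)-L(\sigma q)\big)u-Y(q)w .$$
On the ball $\|e^{-k\phi}w\|_{L^2}+\|q\|\le\delta^2$, the right side has weighted norm $\lesssim\delta^4$ and Lipschitz constant $\lesssim\delta^2$. The contraction principle gives a solution in this ball, and it is smooth by elliptic regularity. Finally, $\sup_{M_t}|\sigma q|\le CB^Ce^{CBt}\|q\|\le\delta$ for $t=c/T^2$ with $c$ small.
\end{proof}

\begin{proof}[\textbf{Proof of Lemma \ref{simple}}]
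Among the pairs $(q,u')$ in a given open neighborhood of $(0,u)$ with $P_{h+\sigma q}u'=0$, choose one for which the kernel has minimal dimension. Rename it $(0,u)$. Put $\mathcal E=\ker P_h$, and suppose that $\dim\mathcal E>1$.

There is $v\in\mathcal E$ with $v^2\notin u\mathcal E$. Otherwise, on a ball where $u\ne0$, the finite-dimensional space $\mathcal E/u$ would be closed under squaring. Each of its elements would then satisfy a polynomial equation and hence be constant. By analyticity this gives $\dim\mathcal E=1$.

The operator $\sigma\A$ is injective by \eqref{coercive}, and trigonometric polynomials are dense. So every linear functional on $u\mathcal E\oplus\R v^2$ has the form $f\mapsto\int L(\sigma q)f$. This has two consequences. First, the map $(q,u')\mapsto P_{h+\sigma q}u'\in L^2$ is a submersion at $(0,u)$, when $u'\in H^2$ and $q$ ranges over a large finite-dimensional space. Second, there is $q_1$ with $L(\sigma q_1)u\perp\mathcal E$ and $\int L(\sigma q_1)v^2\ne0$.

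The implicit function theorem now gives a curve of solutions $(q_t,u_t)$ through $(0,u)$ with $q_t=tq_1+o(t)$. The Lyapunov--Schmidt reduction of $P_{h+\sigma q_t}$ to $\mathcal E$ is the form $t\int L(\sigma q_1)vv'+o(t)$, which is nonzero for small $t\ne0$. So the kernel of $P_{h+\sigma q_t}$ has smaller dimension, a contradiction.
\end{proof}

\section{Proof of the existence of profiles with large gradient}\label{sec:profile}

\subsection{A Euclidean corrugation}
For a function $\Psi$ with nonzero gradient on an open subset of $\R^n$, let $S(\Psi)$ be the maximum of $\operatorname{tr}(\nabla^2\Psi|_\Pi)$ over the two-planes $\Pi$ containing $\nabla\Psi$. We write $\Psi\in\mathcal C(\Omega,A)$ if, on $\Omega$, we have $|\nabla\Psi|\ge1/A$ and $S(\Psi)\ge1/A$, and the derivatives of orders one to three are bounded by $A$.

We first fix a model well. The integral of $\varrho^{-9/10}$ over the unit disc is $2\pi/1.1>5$, where $\varrho$ is the radius. We can therefore choose a function $w\ge0$ on $(0,\infty)$ with $w'\ge-9/(10\varrho)$, vanishing near $0$ and for $\varrho\ge1$, such that $\int_{\mathbb A}e^w>5$ for some annulus $\mathbb A$ on whose closure $w>0$. We also arrange that $t=\sqrt{e^{2w}-1}$ is $C^3$, by letting $w$ vanish like an eighth power at the ends of its support. Then
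\begin{equation}\label{well}
\frac t\varrho+\frac{t't^2}{1+t^2}=t\Big(\frac1\varrho+w'\Big)\ge\frac t{10},\qquad|t'|\le C\sqrt t .
\end{equation}
The second inequality holds for every nonnegative compactly supported $C^2$ function. Let $H=-\int_\varrho^1t$ on the unit disc and $H=0$ on the rest of $[-1,1]^2$, and extend $H$ periodically. Put
$$\Psi_*(X)=X_1+H(X_2,X_3),\qquad\Omega_*=\{X\in(-1,1)^n:\ (X_2,X_3)\in\mathbb A\}.$$
On $\overline{\Omega}_*$ we have $|\nabla\Psi_*|=e^w>1$ and, by \eqref{well}, $S(\Psi_*)>0$. Moreover,
\begin{equation}\label{gain}
\int_{\Omega_*}|\nabla\Psi_*|>\tfrac54\,2^n .
\end{equation}

\begin{lemm}\label{step}
Given a bounded open set $\Omega$, $A\ge1$ and $\ep>0$, there are $A'$, $\delta\in(0,1)$ and a compact set $\Omega'\subset\Omega$ with the following property. Each $\Psi\in\mathcal C(\Omega,A)$ agrees outside $\Omega'$ with some $\Psi'\in\mathcal C(\Omega,A')$ for which there are disjoint cells $\iota_i(\delta\Omega_*)\subset\Omega'$, with $\iota_i$ isometries, and numbers $m_i\in[(1-\ep)\inf|\nabla\Psi|,\,2\sup|\nabla\Psi|]$ such that:
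\begin{itemize}
\item[(i)] modulo constants, $\Psi'(\iota_i(\delta X))/(m_i\delta)$ is within $\ep$ of $\Psi_*$ in $C^3(\Omega_*)$;
\item[(ii)] $\sum_im_i(2\delta)^n\ge(1-\ep)\int_\Omega|\nabla\Psi|$.
\end{itemize}
\end{lemm}

\begin{proof}
All constants depend only on $\Omega$, $A$ and $\ep$. We make two modifications. In each, we fill all but a small fraction of the relevant set by grid cubes of small side $\tau$. On each cube we use a cutoff $0\le\chi\le1$, equal to $1$ on all but a small fraction of the cube, with $|\nabla\chi|\le C\sqrt\chi/\tau$ and $|\nabla^2\chi|\le C/\tau^2$. These fractions are fixed first, in terms of $\ep$ and $A$.

\emph{First modification.} On a cube, choose orthonormal coordinates with $e_1$ parallel to $\nabla\Psi$ at the center and with $\operatorname{span}(e_1,e_2)$ realizing $S(\Psi)$ there. Let $g$ be a smooth periodic function with $g''=\Lambda$ on an interval that fills all but a small fraction of the period. Add $\tau^4\chi\,g(X_3/\tau^2)$ to $\Psi$. The gradient changes by $O(\tau^2)$, and the Hessian by $\chi g''e_3\otimes e_3+O(\tau)$.

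The trace on the plane spanned by the new gradient and $e_2$ is at least $1/A-O(\tau)$. Where $\chi=1$ and $g''=\Lambda$, the trace on the plane spanned by $e_1$ and $e_2\cos\vartheta+e_3\sin\vartheta$ is at least
$$1/A-CA|\sin\vartheta|+\Lambda\sin^2\vartheta-O(\tau)\ge1/(2A),$$
if $\Lambda$ is chosen large and then $\tau$ small. Call the new function $\Psi_1$. It satisfies $S(\Psi_1)\geq1/(2A)$ everywhere. At each point of a union of slabs filling most of $\Omega$, there is a two-plane $E\perp\nabla\Psi_1$ such that the trace is at least $1/(3A)$ on $\operatorname{span}(\nabla\Psi_1,e)$ for \emph{every} nonzero $e\in E$.

\emph{Second modification.} Fill most of these slabs by cubes of a new, much smaller side $\tau$. On such a cube, choose coordinates with $\nabla\Psi_1=me_1$ and $E=\operatorname{span}(e_2,e_3)$ at the center, and divide by $m$. Put $\delta=\tau^3$ and
$$\Psi'=\Psi_1+\delta\chi\,H(X_2/\delta,X_3/\delta).$$
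Let $e_\varrho,e_\vartheta\in E$ be the radial and angular unit vectors of the well at the point considered. Outside the wells $t=0$ and any orthonormal pair will do. Write $y=\chi t$. Then $\nabla\Psi'=e_1+ye_\varrho+O(\tau)$.

Take $\Pi=\operatorname{span}(\nabla\Psi',e_\vartheta)$. A unit vector $v\in\Pi$ orthogonal to $e_\vartheta$ has $|v\cdot e_\varrho|=y/\sqrt{1+y^2}+O(\tau)$. The trace of $\nabla^2\Psi'$ on $\Pi$ has four parts:
\begin{itemize}
\item The Hessian of $\Psi_1$ contributes at least $c-C(y+\tau)$.
\item The Hessian of $H$ contributes $\frac\chi\delta\big(t/\varrho+t'(v\cdot e_\varrho)^2\big)$. Since $y\le t$, \eqref{well} shows that this is at least $\delta^{-1}\big(y/10-C\tau y-C\tau^2\sqrt y\big)$.
\item The mixed terms contribute at least $-Ct\sqrt\chi\,(y+\tau)/\tau\ge-C(y/\tau+\sqrt y)$.
\item The Hessian of $\chi$ contributes at least $-C\delta/\tau^2=-C\tau$.
\end{itemize}
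For small $\tau$, the sum is at least
$$c+\frac y{20\tau^3}-\frac{C\sqrt y}\tau-C\tau\ \ge\ c-C'\tau\ \ge\ c/2 .$$
Hence $\Psi'\in\mathcal C(\Omega,A')$.

The period cubes of side $2\delta$ contained in $\{\chi=1\}$ fill most of each cube. Each contains a cell on which the normalized function is $\Psi_*+O(\tau)$ in $C^3$, modulo constants. Taking $m_i=m$ gives (i) and (ii).
\end{proof}

\begin{prop}\label{euclid}
There are $A,\beta_1,\ep_0>0$, depending only on $n$, with the following property. Let $\Psi_0$ be within $\ep_0$ of $e^{X_1}-1$ in $C^3(B_3)$, and let $T\ge2$. There is $\Psi\in C^3(B_3)$, equal to $\Psi_0$ outside a compact subset of $B_1$, such that $m=|\nabla\Psi|$ satisfies
$$1/A\le m\le AT,\qquad\int_{B_1}m\ge T^{\beta_1}/A .$$
Moreover, each $X\in B_2$ has a radius $r\le1/2$ with $m(X)r\ge1/(AT)$, $S(\Psi)(X)\ge m(X)/(Ar)$, and $|\nabla^j\Psi|\le Am(X)r^{1-j}$ on $B(X,r)$ for $j=2,3$.
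\end{prop}

\begin{proof}
By \eqref{gain}, we can fix $\ep$ so small that every function within $\ep$ of $\Psi_*$ in $C^3(\Omega_*)$ lies in a fixed class $\mathcal C(\Omega_*,A_*)$, has gradient at least $1/(1-\ep)$ in modulus, and has gradient integral at least $\frac65\,2^n/(1-\ep)$. Apply Lemma \ref{step} to $\Psi_0$ on $B_1$. Then apply it to the normalized function on each resulting cell, and continue for $J$ generations.

After the first generation, the same $\delta$, $A'$ and $\Omega'$ occur at every step. The cells of generation $j$ have size comparable to $\delta^j$, and their normalizing slopes lie between $c$ and $C^j$. By (ii), the gradient integral over the cells grows by a factor of at least $6/5$ per generation. Thus $c\le m\le C^{J+1}$ and $\int_{B_1}m\ge c(6/5)^J$.

Let $2\ep'=\operatorname{dist}(\Omega',\partial\Omega_*)$. Given $X$, let $j$ be the last generation for which $X$ lies in a cell at normalized distance more than $\ep'$ from its boundary, with $j=0$ if there is none. On a ball of radius $r=c\delta^j$ about $X$, no cell of a later generation is modified. So on this ball the final function, normalized at generation $j$, satisfies the bounds of a fixed class $\mathcal C$. This gives the required local bounds, with $m(X)r\ge c\delta^J$. Take $J=\lfloor c\log T\rfloor$ with $c$ small.
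\end{proof}

\subsection{The profile on the manifold}

\begin{proof}[\textbf{Proof of Lemma \ref{profile}}]
Let $\phi_0=F(d)$, where $F(0)=0$ and $F'(d)=-de^{-\omega d}$. Then $\phi_0=-d^2/2+O(d^3)$. We first check the sign of $\B$ in \eqref{bracket} for $W=e^{2h_*}=e^{-\omega^2D}$. In this computation the constants are independent of $\omega$.

Suppose $0<d\le d_0$. Since $\gamma$ is a geodesic, there is a unit vector $e\perp\nabla d$ with $|\nabla^2d(e,e)|\le Cd$. Take $\eta$ parallel to $e$, and put $Y=F'^2+W$, a function of $d$. Then
$$\B\ge\tfrac12|F'|\,(-Y'-CdY).$$
For $d\le2/\omega$ we have $Y\le2$ and $-Y'\ge(2e^{-4}\omega^2-2)d$. For $2/\omega\le d\le d_0$ we have $-Y'\ge\omega Y$. So $\B>0$ for large $\omega$, and $\B\geq cd^2$ near $\gamma$.

Suppose $d(z)\ge d_0$. Take a point $z'$ on a minimizing geodesic from $z$ to $\gamma$, at a small fixed distance from $z$. Then $F(\operatorname{dist}(\cdot,z')+d(z'))$ is a smooth minorant of $\phi_0$ near $z$ that touches it at $z$. For any $\eta$ it gives
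$$\B\ge|F'|\big((\omega-C)F'^2-C\omega^2W\big).$$
This is positive for large $\omega$, because $W\le e^{-\omega^2d_0^2}$ while $F'^2\ge d_0^2e^{-2\omega\operatorname{diam}M}$.

For $h\in\U$ we have $|h-h_*|\le\ep_*$ and $|\nabla(h-h_*)|\le C\ep_*d$. These change $\B$ by at most $C(\omega)\ep_*d^2$. Hence, for small $\ep_*$, the function $\phi_0$ is $A(d_1)$-admissible on $\{d\ge d_1\}$ with a fixed radius less than $1/(2\omega)$.

Now fix $z_*$ with $d(z_*)=d_0/2$. Take normal coordinates at $z_*$ with first axis along $-\nabla d$. As $\omega\to\infty$,
$$\Psi_0(X)=\frac{\omega}{|F'(d_0/2)|}\Big(\phi_0\big(\exp_{z_*}(X/\omega)\big)-\phi_0(z_*)\Big)\longrightarrow e^{X_1}-1\quad\text{in }C^3(B_3).$$
Replace $\Psi_0$ by the function $\Psi$ of Proposition \ref{euclid}. This defines $\phi_T$, and we let $\mathbb B$ be the image of $B_1$. Properties (a) and (c) and the Lipschitz bound follow at once.

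It remains to check (b) on the image of $B_2$. In the coordinates $X$, the rescaled metric is Euclidean up to $O(\omega^{-2})$ in $C^2$. So the bounds of Proposition \ref{euclid} hold for covariant derivatives, with a larger constant independent of $T$ and $\omega$. In the original units they give $m\ge c|F'(d_0/2)|$ and a plane $\Pi\ni\xi$ on which the trace of $\nabla^2\phi_T$ is at least $cm/r$, while $|\nabla^2\phi_T|\le Cm/r$. Taking $\eta\in\Pi$, we get
$$\B\ge c\,m^3/r-CWm/r-|\nabla W|\,m .$$
On this ball $W+|\nabla W|\le e^{-c\omega^2}$, whereas $m\ge ce^{-\omega d_0}$. Thus $\B\ge cm^3/(2r)$ for large $\omega$, uniformly in $T$ and $h\in\U$.
\end{proof}

\end{document}
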